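\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\D}{{\rm D}}
\newcommand{\HH}{{\rm H}}
\newcommand{\vH}{\vec{\rm H}}
\newcommand{\rmd}{\,{\rm d}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ffi}{\varphi}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}

\begin{document}

\title{The volumetric Minkowski inequality in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By means of an optimal transport onto the unit sphere, we bound from below the total mean curvature of a closed $(n-1)$-dimensional submanifold of $\R^N$, $N\geq n\geq3$, in terms of the volume enclosed by its $n$-dimensional projections, counted with multiplicity. The constant is sharp, and no convexity or embeddedness is assumed. We also obtain sharp inequalities for varifolds, for polyhedra and for linked submanifolds, as well as a sharp $L^1$ inequality of Wente type. The Minkowski inequality for the area of mean convex domains in dimension $n\geq4$ is left open.
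\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem and statement of the main result.}

For a smooth bounded convex domain $\Omega\subset\R^n$, $n\geq3$, with mean curvature $\HH$, the Minkowski inequality reads
\begin{equation}
\label{eq:area}
\left(\frac{|\partial\Omega|}{|\Sph^{n-1}|}\right)^{\frac{n-2}{n-1}}
\leq\,\frac1{|\Sph^{n-1}|}\int_{\partial\Omega}\frac{|\HH|}{n-1}\rmd\sigma .
\end{equation}
Together with the isoperimetric inequality, it gives the \emph{volumetric Minkowski inequality}
\begin{equation}
\label{eq:vol}
\left(\frac{|\Omega|}{|\B^{n}|}\right)^{\frac{n-2}{n}}
\leq\,\frac1{|\Sph^{n-1}|}\int_{\partial\Omega}\frac{|\HH|}{n-1}\rmd\sigma .
\end{equation}
In~\cite{AM}, Agostiniani and Mazzieri used the electrostatic potential to prove a weighted form of~\eqref{eq:area} for arbitrary smooth domains, and they recorded the question whether~\eqref{eq:area} itself holds for all mean convex ones. The answer is affirmative for domains that are in addition starshaped, by Guan and Li~\cite{GL}, or outward minimizing, by an argument of Huisken (see~\cite{FS,AFM}). In $\R^3$, inequality~\eqref{eq:area} has recently been established for all smooth domains by Li and Li~\cite{LL} and by Fogagnolo and Mazzieri~\cite{FM}. For $n\geq4$ the question is open, and we have not been able to settle it.

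What we do here is to remove the remaining geometric hypotheses from~\eqref{eq:vol}. This inequality was obtained by optimal transport, under curvature assumptions, by Chang and Wang~\cite{CW}. It was then proved for every smooth bounded domain by Agostiniani, Fogagnolo and Mazzieri~\cite{AFM}. The latter proof takes place in $\R^n\setminus\Omega$, and so it needs a hypersurface with an exterior. We consider instead submanifolds of any codimension, possibly with self-intersections.

To say what volume they enclose, let $(\Sigma,g)$ be a closed oriented Riemannian manifold of dimension $n-1$, and let $\Phi:\Sigma\to\R^n$ be a smooth map. For $y\notin\Phi(\Sigma)$, the \emph{winding number} $w_\Phi(y)$ is the degree of $(\Phi-y)/|\Phi-y|:\Sigma\to\Sph^{n-1}$. Define $\bn:\Sigma\to\R^n$ by
\begin{equation}
\label{eq:n}
\langle\bn,\xi\rangle=\det\big(\xi,d\Phi(e_1),\dots,d\Phi(e_{n-1})\big),\qquad\xi\in\R^n,
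\end{equation}
where $e_1,\dots,e_{n-1}$ is a positive orthonormal frame, so that $|\bn|$ is the Jacobian of $\Phi$. The degree formula and Stokes' Theorem, applied to the map $(t,z)\mapsto t\Phi(z)$ on $[0,1]\times\Sigma$, show that $w_\Phi$ is integrable, has compact support, and satisfies
\begin{equation}
\label{eq:stokes}
\int_{\R^n}w_\Phi\,\dive Y\rmd y=\int_\Sigma\langle Y\circ\Phi,\bn\rangle\rmd\sigma
\end{equation}
for every smooth vector field $Y$. For an isometric immersion $x:\Sigma\to\R^N$, we denote by $\vH=\Delta_gx$ the mean curvature vector.

\begin{theorem}[Volumetric Minkowski Inequality]
\label{thm:main}
Let $N\geq n\geq3$, and let $x:\Sigma\to\R^N$ be a smooth immersion of a closed oriented manifold of dimension $n-1$. Let $\pi$ be the orthogonal projection onto an oriented $n$-dimensional subspace $\Pi$, and let $w$ be the winding number of $\pi\circ x$.
\begin{itemize}
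\item[(i)] \underline{Inequality.} We have
\begin{equation}
\label{eq:main}
\left(\frac1{|\B^n|}\int_\Pi|w|^{\frac n{n-2}}\rmd y\right)^{\frac{n-2}n}
\leq\,\frac1{|\Sph^{n-1}|}\int_\Sigma\frac{|\vH|}{n-1}\rmd\sigma .
\end{equation}
\item[(ii)] \underline{Rigidity.} If $\Sigma$ is connected, equality holds if and only if $x$ embeds $\Sigma$ as a round sphere in an affine $n$-plane parallel to $\Pi$.
\end{itemize}
\end{theorem}

\begin{remark}
For the boundary of a smooth domain of $\R^n$, inequality~\eqref{eq:main} is~\eqref{eq:vol}, and only the proof is new. We are not aware of an earlier sharp inequality of this kind in codimension greater than one. Brendle's form of the Michael--Simon inequality~\cite{Bre} applies in every codimension, but it is strict on round spheres.
\end{remark}

\begin{remark}
The left-hand side of~\eqref{eq:main} is homogeneous of degree one in $w$. If the projection winds at least $k$ times around each point of a set $A$, then the total mean curvature of $\Sigma$ is at least $k$ times that of the ball of volume $|A|$. A sphere taken $k$ times shows that the factor $k$ is optimal. For comparison, the area inequality~\eqref{eq:area} and the isoperimetric inequality would only give the factor $k^{(n-2)/(n-1)}$.
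\end{remark}

\subsection{Geometric implications.}
\label{sub:geom}

The proof uses the mean curvature only through the first variation of the area. For this reason it applies to singular objects as well.

\begin{theorem}[Varifolds and Polyhedra]
\label{thm:var}
Let $E\subset\R^n$, $n\geq3$, be a bounded set of finite perimeter. Let $V$ be a compactly supported $(n-1)$-varifold which dominates, as a measure, the multiplicity one varifold of the reduced boundary $\partial^*E$. Then
\begin{equation}
\label{eq:var}
(n-1)\,|\Sph^{n-1}|\left(\frac{|E|}{|\B^n|}\right)^{\frac{n-2}n}\leq\,\|\delta V\|(\R^n).
\end{equation}
In particular, let $E$ be a polyhedron, not necessarily convex, in which each $(n-2)$-dimensional face $e$ lies in exactly two facets, whose outer normals form an angle $\theta_e\in[0,\pi]$. Then
\begin{equation}
\label{eq:poly}
(n-1)\,|\Sph^{n-1}|\left(\frac{|E|}{|\B^n|}\right)^{\frac{n-2}n}\leq\,\sum_e2\sin(\theta_e/2)\,|e| ,
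\end{equation}
and the constant cannot be improved.
\end{theorem}

Rounding the edges and applying~\eqref{eq:vol} leads to~\eqref{eq:poly} with the larger weights $\theta_e$. The improvement is specific to $n\geq3$: for an equilateral triangle, the left-hand side of~\eqref{eq:poly} is $2\pi$, while the right-hand side is $3\sqrt3$.

For $n=3$ the result extends to arbitrary maps of Riemann surfaces. Wente~\cite{Wen} bounds the enclosed volume by the Dirichlet energy. We bound it by the $L^1$-norm of the Laplacian, a conformally invariant quantity which does not control that energy.

\begin{theorem}[$L^1$ Wente-type Inequality]
\label{thm:wente}
For every smooth map $\Phi:\Sigma\to\R^3$ of a closed oriented Riemannian surface,
\begin{equation}
\label{eq:wente}
\left|\int_\Sigma\big\langle\Phi,\,d\Phi(e_1)\times d\Phi(e_2)\big\rangle\rmd\sigma\right|
\,\leq\,3\int_{\R^3}|w_\Phi|^3\rmd y
\,\leq\,\frac1{128\pi^2}\left(\int_\Sigma|\Delta_g\Phi|\rmd\sigma\right)^{3}.
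\end{equation}
Equality holds throughout for the standard embedding of the round sphere.
\end{theorem}

The number $w(y)$ in Theorem~\ref{thm:main} is, up to sign, the linking number of $\Sigma$ with the affine space $\pi^{-1}(y)$. We complement that theorem with a statement about linking with an arbitrary set. It is the counterpart, for the total mean curvature, of the solution of Gehring's link problem by Bombieri and Simon~\cite{BS} and by Gage~\cite{Gag}.

\begin{theorem}[Link Inequality]
\label{thm:link}
Let $x:\Sigma\to\R^N$ be as in Theorem~\ref{thm:main}. Let $\Gamma\subset\R^N$ be a closed set at distance $d>0$ from $x(\Sigma)$, and suppose that $x_*[\Sigma]\neq0$ in $H_{n-1}(\R^N\setminus\Gamma;\mathbb Z)$. Then
\begin{equation}
\label{eq:link}
d^{\,n-2}\,\leq\,\frac1{|\Sph^{n-1}|}\int_\Sigma\frac{|\vH|}{n-1}\rmd\sigma .
\end{equation}
Equality holds for a round sphere of $\Pi$ centred at the origin, with $\Gamma=\Pi^\perp$.
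\end{theorem}

\subsection{Strategy of the proof.}

The projection of $\Sigma$ need not be an immersion, so we project the stress tensor of $\Sigma$ instead. The outcome is a measure $\bS$ on $\R^n$, with values in the nonnegative symmetric matrices, whose divergence has mass at most $\int|\vH|$. The relation between $\bS$ and $\D w$ can be expressed by a \emph{convex} constraint. It therefore survives mollification, and the problem becomes a Sobolev-type inequality for smooth functions.

To prove that inequality, we transport the density $|w|^{n/(n-2)}$ onto the unit \emph{sphere}, and we test the divergence of $\bS$ against the transport map. Since the target has one dimension less than the source, the fibres of the map are half-lines, all carrying the same mass. The total mean curvature then dominates an average of weighted one-dimensional total variations of $w$. Each of them is estimated by a Hardy inequality, which is sharp precisely for the exponent $n/(n-2)$.

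Several ingredients come from earlier work. The use of transport maps for sharp inequalities goes back to Gromov (see~\cite{CNV}). Serre~\cite{Ser} tested positive tensors against the transport onto a ball, and his inequality was carried over to submanifolds by Pham~\cite{Pha}. Projections onto a subspace are used for Michael--Simon inequalities by Castillon~\cite{Cas} and, following ideas of Almgren, by De Philippis and Pigati~\cite{DP}. Transport between spaces of different dimensions appears in~\cite{MP,BE}. The estimate of the Jacobian along a ray is of Heintze--Karcher type~\cite{HK}, and the reduction to dimension one is in the spirit of needle decompositions~\cite{Kla}. Our contribution is the convex constraint and its combination with the transport onto the sphere.

\subsection{Concluding remarks and further directions.}

The area cannot replace the volume in Theorem~\ref{thm:var}. To see this, consider the double cones
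\[
\big\{(y',y_n)\in\R^{n-1}\times\R\,:\,|y_n|\leq\ep(1-|y'|)\big\}.
\]
As $\ep\to0$, their area tends to $2|\B^{n-1}|$ and their total first variation tends to $2(n-1)|\B^{n-1}|$. The analogue of~\eqref{eq:area} would then give $2|\B^{n-1}|\geq|\Sph^{n-1}|$, which is false. Thus a proof of~\eqref{eq:area} for $n\geq4$ must use more than the first variation formula. We also do not know whether~\eqref{eq:main} remains true when the integral on the left is replaced by the least volume of a filling of $\Sigma$.

\subsection{Plan of the paper.}

In Section~\ref{sec:tensor} we state the tensor version of the inequality, Theorem~\ref{thm:tensor}, and we derive Theorem~\ref{thm:main} from it. Section~\ref{sec:rays} contains the decomposition into rays and the proof of Theorem~\ref{thm:tensor}. The statements of Subsection~\ref{sub:geom} are proved in Section~\ref{sec:cons}. From now on we set
\[
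m=n-1\geq2,\qquad p=\frac n{n-2}.
\]

\section{A reformulation in terms of positive tensors}
\label{sec:tensor}

\subsection{A convex cone.}

For a symmetric $n\times n$ matrix $S$ and $\xi\in\Sph^{m}$, let $S_\xi$ denote the restriction of the quadratic form $S$ to the hyperplane $\xi^\perp$. We define
\[
\cK=\Big\{(S,v)\,:\,S\geq0,\ v\in\R^n,\ (\det S_\xi)^{1/m}\geq|\langle v,\xi\rangle|\ \text{ for every }\xi\in\Sph^m\Big\}.
\]

\begin{lemma}
\label{lem:cone}
The set $\cK$ is a closed convex cone with the following properties.
\begin{itemize}
\item[(i)] Let $(S,v)\in\cK$ and $\xi\in\Sph^m$, and let $K\geq0$ be a symmetric matrix with $K\xi=0$. Then
\[
\tr(SK)\,\geq\,m\,(\det K_\xi)^{1/m}\,|\langle v,\xi\rangle| .
\]
\item[(ii)] Let $a_1,\dots,a_m\in\R^n$, and define $\bn$ by $\langle\bn,\xi\rangle=\det(\xi,a_1,\dots,a_m)$. If $|\bn|\leq1$, or if $n=3$, then $\big(\sum_ia_i\otimes a_i,\pm\bn\big)\in\cK$.
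\end{itemize}
\end{lemma}

\begin{proof}
On nonnegative $m\times m$ matrices, the function $\det^{1/m}$ is continuous, concave and homogeneous of degree one. Hence $\cK$ is a closed convex cone.

In (i), the condition $K\xi=0$ gives $\tr(SK)=\tr(S_\xi K_\xi)$. By the arithmetic-geometric mean inequality, this is at least $m(\det S_\xi\det K_\xi)^{1/m}$, and the claim follows.

In (ii), let $S=\sum_ia_i\otimes a_i$. Let $L$ be the $m\times m$ matrix whose columns are the projections of the $a_i$ onto $\xi^\perp$, written in an orthonormal basis. Then $S_\xi=LL^T$ and $|\det L|=|\langle\bn,\xi\rangle|$. Therefore
\[
(\det S_\xi)^{1/m}=|\langle\bn,\xi\rangle|^{2/m}.
\]
The right-hand side equals $|\langle\bn,\xi\rangle|$ if $m=2$, and it is at least $|\langle\bn,\xi\rangle|$ if $m\geq2$ and $|\bn|\leq1$.
\end{proof}

\subsection{The tensor version of the inequality.}

Let $\bS$ be a finite measure on $\R^n$ with values in the symmetric matrices, and let $w\in BV(\R^n)$. We call the pair $(\bS,w)$ \emph{admissible} if both have compact support and
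\[
\big(\bS(A),\D w(A)\big)\in\cK\qquad\text{for every Borel set }A\subset\R^n.
\]
The mass of the divergence of $\bS$, possibly infinite, is
\[
\|\dive\bS\|=\sup\left\{\int_{\R^n}\langle\D Y,{\rm d}\bS\rangle\,:\,Y\in C_c^\infty(\R^n;\R^n),\ |Y|\leq1\right\}.
\]

\begin{theorem}[Volumetric Minkowski Inequality -- Tensor Version]
\label{thm:tensor}
Every admissible pair satisfies
\begin{equation}
\label{eq:tensor}
m\,|\Sph^{m}|\left(\frac1{|\B^n|}\int_{\R^n}|w|^p\rmd y\right)^{1/p}\leq\,\|\dive\bS\| .
\end{equation}
\end{theorem}

The proof is given in Section~\ref{sec:rays}. We first record what the theorem says about maps. The freedom in the choice of the metric will be used for the rigidity statement.

\begin{corollary}
\label{cor:maps}
Let $\Phi:(\Sigma,g)\to\R^n$ be a smooth map of a closed oriented Riemannian $m$-manifold. If $n\geq4$, assume that $|\bn|\leq1$ on $\Sigma$. Then
\begin{equation}
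\label{eq:maps}
m\,|\Sph^{m}|\left(\frac1{|\B^n|}\int_{\R^n}|w_\Phi|^p\rmd y\right)^{1/p}\leq\,\int_\Sigma|\Delta_g\Phi|\rmd\sigma .
\end{equation}
\end{corollary}

\begin{proof}
For a Borel set $A\subset\R^n$, put
\[
\bS(A)=\int_{\Phi^{-1}(A)}\sum_{i=1}^md\Phi(e_i)\otimes d\Phi(e_i)\rmd\sigma .
\]
By~\eqref{eq:stokes}, we have $w_\Phi\in BV(\R^n)$ and $\D w_\Phi(A)=-\int_{\Phi^{-1}(A)}\bn\rmd\sigma$. The integral of a function with values in a closed convex cone belongs to the cone. Hence $(\bS,w_\Phi)$ is admissible, by Lemma~\ref{lem:cone}-(ii). Moreover,
\[
\int_{\R^n}\langle\D Y,{\rm d}\bS\rangle
=\int_\Sigma\big\langle d(Y\circ\Phi),d\Phi\big\rangle\rmd\sigma
=-\int_\Sigma\langle Y\circ\Phi,\Delta_g\Phi\rangle\rmd\sigma ,
\]
so that $\|\dive\bS\|\leq\int_\Sigma|\Delta_g\Phi|\rmd\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Theorem~\ref{thm:tensor}]
Let $g$ be the induced metric, identify $\Pi$ with $\R^n$, and set $\Phi=\pi\circ x$. Since $\pi$ does not increase lengths, we have $|\bn|\leq1$. Also, $\Delta_g\Phi=\pi\vH$. Thus (i) follows from~\eqref{eq:maps} and from $|\pi\vH|\leq|\vH|$.

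The spheres described in (ii) clearly give equality. Conversely, suppose that $\Sigma$ is connected and that equality holds. Then $\pi\vH=\vH$ everywhere, so that $x-\Phi$ is harmonic, hence constant. It follows that $\Phi$ is an isometric immersion into $\R^n$, with unit normal $\nu=\bn$, which achieves equality in~\eqref{eq:maps}. Write $\nabla\nabla\Phi=-{\rm h}\,\nu$ and $\HH=\tr{\rm h}$. The open set $U=\{\HH\neq0\}$ is not empty, because $\Phi$ is not constant.

Let $Q$ be a smooth trace-free symmetric endomorphism of $T\Sigma$ with compact support in $U$, and consider the metrics $g_\tau=g({\rm e}^{-\tau Q}\,\cdot\,,\cdot)$. They all have the same volume form as $g$. Hence neither $\bn$ nor the left-hand side of~\eqref{eq:maps} depends on $\tau$. By Corollary~\ref{cor:maps}, the function
\[
\tau\,\longmapsto\,\int_\Sigma|\Delta_{g_\tau}\Phi|\rmd\sigma
=\int_\Sigma\big|\dive_g({\rm e}^{\tau Q}\nabla\Phi)\big|\rmd\sigma
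\]
has a minimum at $\tau=0$. It is differentiable there, since $\Delta_g\Phi=-\HH\nu$ does not vanish on the support of $Q$. As
\[
\dive_g(Q\nabla\Phi)=d\Phi(\dive_gQ)-\langle Q,{\rm h}\rangle\,\nu
\]
and the first summand is tangential, the vanishing of the derivative gives
\[
\int_U{\rm sgn}(\HH)\,\langle Q,{\rm h}\rangle\rmd\sigma=0 .
\]
Since $Q$ is arbitrary, ${\rm h}=(\HH/m)\,g$ on $U$. By the Codazzi equations and $m\geq2$, the function $\HH$ is locally constant on $U$. If $\HH_0\neq0$ is one of its values, the set $\{\HH=\HH_0\}$ is thus open and closed, and it coincides with $\Sigma$. Consequently $\Phi-(m/\HH_0)\nu$ is constant, and $\Phi$ is a covering map onto a round sphere. This sphere is simply connected, so $\Phi$ is an embedding.
\end{proof}

\section{Transport rays and proof of Theorem~\ref{thm:tensor}}
\label{sec:rays}

We rely on three standard results.
\begin{itemize}
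\item[(a)] \emph{Brenier's Theorem} (\cite{Bren}; see also~\cite[Chapter 2]{Vil1}). Let $\mu$ and $\mu'$ be measures of the same finite positive mass, carried by compact sets $Z,Z'\subset\R^n$, with $\mu$ absolutely continuous. Then there are continuous functions $\ffi$ on $\R^n$ and $\psi$ on $Z'$ such that
\begin{equation}
\label{eq:dual}
\ffi(y)=\max_{\xi\in Z'}\big(\langle y,\xi\rangle-\psi(\xi)\big),\qquad
\psi(\xi)=\max_{y\in Z}\big(\langle y,\xi\rangle-\ffi(y)\big),
\end{equation}
and $\D\ffi$ pushes $\mu$ forward to $\mu'$. No regularity of $\mu'$ is required.
\item[(b)] \emph{Alexandrov's Theorem} (see~\cite[Chapter 14]{Vil2}). At almost every point, a semiconvex function has a second order Taylor expansion, and its gradient, restricted to the set where it exists, is differentiable, with derivative the Hessian of that expansion. For a convex function, this Hessian is the density of the absolutely continuous part of the distributional Hessian, and the singular part is nonnegative.
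\item[(c)] \emph{The Area Formula} (see~\cite[3.1.8 and 3.2.5]{Fed}). It holds for a map which is differentiable, relative to its Borel domain, at every point of that domain. Indeed, the domain is then a countable union of sets on which the map is Lipschitz.
\end{itemize}

\subsection{Decomposition into rays.}

\begin{proposition}[Ray Decomposition]
\label{prop:rays}
Let $f\geq0$ be continuous with compact support in $\R^n$, and let $\int f\rmd y=c\,|\Sph^m|$, with $c>0$. Then there are a convex $1$-Lipschitz function $\ffi$ on $\R^n$ and, for almost every $\xi\in\Sph^m$, a half-line
\[
s\longmapsto\gamma_\xi(s),\qquad s\geq s_0(\xi),\qquad\dot\gamma_\xi=\xi,
\]
and a smooth function $\rho_\xi:(s_0(\xi),+\infty)\to(0,+\infty)$, depending measurably on $\xi$, with the following properties.
\begin{itemize}
\item[(i)] For every Borel function $u\geq0$,
\[
\int_{\R^n}u\rmd y\,\geq\int_{\Sph^m}\int_{s_0(\xi)}^{+\infty}u(\gamma_\xi(s))\,\rho_\xi(s)^m\rmd s\rmd\xi .
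\]
\item[(ii)] For almost every $\xi$, we have $\displaystyle\int_{s_0(\xi)}^{+\infty}f(\gamma_\xi(s))\,\rho_\xi(s)^m\rmd s=c$.
\item[(iii)] For almost every $(\xi,s)$ with $s>s_0(\xi)$, the Alexandrov Hessian $K$ of $\ffi$ exists at $\gamma_\xi(s)$, and
\[
K\xi=0,\qquad(\det K_\xi)^{1/m}=1/\rho_\xi(s).
\]
\item[(iv)] For $s>s_0(\xi)$, we have $\rho_\xi'(s)\geq1$.
\end{itemize}
\end{proposition}

\begin{proof}
Apply (a) with $\mu=f\rmd y$, $Z={\rm supp}\,f$, $\mu'=c\rmd\xi$ and $Z'=\Sph^m$. By~\eqref{eq:dual}, the function $\ffi$ is convex and $1$-Lipschitz. The function $\psi$ is a maximum of functions that are uniformly bounded in $C^2(\Sph^m)$, so it is semiconvex in local charts. Let $G\subset\Sph^m$ be a Borel set of full measure on which the conclusion of (b) holds for $\psi$. With $\nabla$ the covariant derivative of the sphere, define, for $\xi\in G$ and $s\in\R$,
\[
\gamma(\xi,s)=\gamma_\xi(s)=\nabla\psi(\xi)+s\,\xi,\qquad
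R(\xi,s)=\nabla\nabla\psi(\xi)+s\,{\rm I}.
\]
Here $R(\xi,s)$ is a symmetric endomorphism of $\xi^\perp$. The map $\gamma$ is differentiable relative to $G\times\R$, with
\begin{equation}
\label{eq:dgamma}
d\gamma(v,\tau)=Rv+\big(\tau-\langle\nabla\psi,v\rangle\big)\,\xi,\qquad v\in\xi^\perp,\ \tau\in\R .
\end{equation}
In particular, its Jacobian is $|\det R|$.

\smallskip
\emph{Step 1: the rays.} Since $\langle\gamma_\xi(s),\xi\rangle=s$, the continuous function
\[
s\longmapsto\ffi(\gamma_\xi(s))-s+\psi(\xi)
\]
is nonnegative, by~\eqref{eq:dual}. It is also nonincreasing, because $\ffi$ is $1$-Lipschitz. Let $\cC$ be the Borel set of the pairs $(\xi,s)\in G\times\R$ at which it vanishes. At such a pair, the function $\eta\mapsto\langle\gamma_\xi(s),\eta\rangle-\psi(\eta)$ attains its maximum over $\Sph^m$ at $\xi$, and the second order condition gives $R(\xi,s)\geq0$. Therefore
\[
\cC=\{(\xi,s)\in G\times\R\,:\,s\geq s_0(\xi)\}
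\]
for a Borel function $s_0:G\to(-\infty,+\infty]$, and $R>0$ for $s>s_0(\xi)$. On $\cC$ we set $\rho_\xi(s)=(\det R(\xi,s))^{1/m}$. Since $\partial_sR={\rm I}$, the arithmetic-geometric mean inequality yields
\[
\rho_\xi'=\rho_\xi\,\frac{\tr R^{-1}}m\,\geq\,\rho_\xi\,(\det R)^{-1/m}=1 ,
\]
which is (iv).

\smallskip
\emph{Step 2: the change of variables.} Let $y$ be a point where $\ffi$ is differentiable. Every maximizer in the first formula of~\eqref{eq:dual} is a subgradient of $\ffi$ at $y$. Hence $\D\ffi(y)$ belongs to $\Sph^m$ and is the only maximizer. It follows that $y$ has at most one preimage in $\cC$ under $\gamma$, namely
\[
(\xi,s)=\big(\D\ffi(y),\langle y,\D\ffi(y)\rangle\big).
\]
Conversely, suppose that $\xi=\D\ffi(y)$ belongs to $G$. The first order condition at the maximizer reads $y-\langle y,\xi\rangle\xi=\nabla\psi(\xi)$, so that $y\in\gamma(\cC)$. Since $G$ has full measure and $\D\ffi$ pushes $\mu$ forward to $\mu'$, this is the case for $\mu$-almost every $y$.

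By the Area Formula, every Borel function $u\geq0$ thus satisfies
\begin{equation}
\label{eq:areaformula}
\int_{\gamma(\cC)}u\rmd y=\int_{\cC}u(\gamma_\xi(s))\,\rho_\xi(s)^m\rmd s\rmd\xi ,
\end{equation}
and (i) follows. As $\rho_\xi(s)>0$ almost everywhere in $\cC$, formula~\eqref{eq:areaformula} also shows that the preimage in $\cC$ of a negligible set is negligible. Hence, for almost every $(\xi,s)\in\cC$, the conclusion of (b) holds for $\ffi$ at $\gamma(\xi,s)$, and
\begin{equation}
\label{eq:inverse}
\D\ffi(\gamma(\xi,s))=\xi .
\end{equation}
Now choose $u=f\cdot(\zeta\circ\D\ffi)$ in~\eqref{eq:areaformula}, where $\zeta\geq0$ is a Borel function on $\Sph^m$. Since $\mu$ is carried by $\gamma(\cC)$, we obtain
\[
c\int_{\Sph^m}\zeta\rmd\xi
=\int_G\zeta(\xi)\int_{s_0(\xi)}^{+\infty}f(\gamma_\xi(s))\,\rho_\xi(s)^m\rmd s\rmd\xi .
\]
This proves (ii). In particular, $s_0$ is finite almost everywhere.

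\smallskip
\emph{Step 3: the Hessian.} Almost every $(\xi,s)\in\cC$ is a density point of the set where~\eqref{eq:inverse} holds, and is such that $\D\ffi$ is differentiable at $\gamma(\xi,s)$, with derivative $K$. At such a point the chain rule gives $K\,d\gamma(v,\tau)=v$ for all $v\in\xi^\perp$ and $\tau\in\R$. By~\eqref{eq:dgamma}, this means that $K\xi=0$ and $KRv=v$. Hence $K_\xi=R^{-1}$, and (iii) follows.
\end{proof}

\subsection{The inequality along a ray and the conclusion.}

\begin{lemma}[Hardy Inequality]
\label{lem:hardy}
Let $\rho:(s_0,+\infty)\to(0,+\infty)$ be of class $C^1$, with $\rho'\geq1$, and let $u\in C^1([s_0,+\infty))$ vanish for large $s$. Then
\[
\left(n\int_{s_0}^{+\infty}|u|^p\rho^{\,n-1}\rmd s\right)^{1/p}\leq\int_{s_0}^{+\infty}|u'|\,\rho^{\,n-2}\rmd s .
\]
\end{lemma}

\begin{proof}
For every $t>s_0$, we have
\[
n\int_{s_0}^t\rho^{\,n-1}\rmd s\,\leq\,n\int_{s_0}^t\rho^{\,n-1}\rho'\rmd s\,\leq\,\rho(t)^n .
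\]
Thus the indicator function $\mathbf 1_{(s_0,t)}$ has norm at most $\rho(t)^{n/p}=\rho(t)^{n-2}$ in $L^p(n\rho^{\,n-1}\rmd s)$. Since
\[
|u(s)|\leq\int_{s_0}^{+\infty}\mathbf 1_{(s_0,t)}(s)\,|u'(t)|\rmd t ,
\]
the statement follows from the triangle inequality in that space.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tensor}]
Suppose first that $w$ is smooth and that $\bS$ has a smooth density $S$, with $(S(y),\D w(y))\in\cK$ for every $y$. We may assume that $w\not\equiv0$. Apply Proposition~\ref{prop:rays} to $f=|w|^p$, and observe that
\begin{equation}
\label{eq:c}
n\,c=\frac1{|\B^n|}\int_{\R^n}|w|^p\rmd y .
\end{equation}
We have $|\D\ffi|\leq1$ and $S\geq0$, and the singular part of the distributional Hessian of $\ffi$ is nonnegative. Hence
\[
\|\dive\bS\|=\int_{\R^n}|\dive S|\rmd y\,\geq\,-\int_{\R^n}\langle\dive S,\D\ffi\rangle\rmd y\,\geq\int_{\R^n}\tr(SK)\rmd y ,
\]
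where $K$ is the Alexandrov Hessian of $\ffi$. The last integrand is nonnegative, so Proposition~\ref{prop:rays}-(i) applies to it. Set $u_\xi=w\circ\gamma_\xi$, so that $u_\xi'=\langle\D w(\gamma_\xi),\xi\rangle$. By Lemma~\ref{lem:cone}-(i) and Proposition~\ref{prop:rays}-(iii), for almost every $(\xi,s)$ we have
\[
\tr(SK)(\gamma_\xi(s))\,\geq\,m\,\frac{|u_\xi'(s)|}{\rho_\xi(s)} .
\]
Since $m-1=n-2$, we arrive at
\[
\|\dive\bS\|\,\geq\,m\int_{\Sph^m}\int_{s_0(\xi)}^{+\infty}|u_\xi'|\,\rho_\xi^{\,n-2}\rmd s\rmd\xi .
\]
By Proposition~\ref{prop:rays}-(ii),(iv) and Lemma~\ref{lem:hardy}, the inner integral is at least $(nc)^{1/p}$ for almost every $\xi$. In view of~\eqref{eq:c}, this proves~\eqref{eq:tensor} in the smooth case.

For a general admissible pair, let $\eta_\ep\geq0$ be a standard mollifier, and set $S_\ep=\bS*\eta_\ep$ and $w_\ep=w*\eta_\ep$. These are smooth and compactly supported. The value $(S_\ep(y),\D w_\ep(y))$ is the integral of a nonnegative continuous function against the $\cK$-valued measure $(\bS,\D w)$. It belongs to $\cK$, because $\cK$ is a closed convex cone. Moreover, $\int|\dive S_\ep|\rmd y\leq\|\dive\bS\|$, and $w_\ep\to w$ almost everywhere. The smooth case and Fatou's Lemma complete the proof.
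\end{proof}

\section{Consequences and complements}
\label{sec:cons}

\subsection{Singular boundaries.}

\begin{proof}[Proof of Theorem~\ref{thm:var}]
Identify each hyperplane with the orthogonal projection $P$ onto it, and set
\[
\bS(A)=\int_{\{y\in A\}}P\rmd V(y,P).
\]
By the definition of the first variation, $\|\dive\bS\|=\|\delta V\|(\R^n)$. Let $\nu$ be the outer normal of $E$. By assumption,
\[
\bS(A)=\int_{A\cap\partial^*E}({\rm I}-\nu\otimes\nu)\rmd\mathcal H^{m}+\bS'(A),
\qquad
\D\mathbf 1_E(A)=-\int_{A\cap\partial^*E}\nu\rmd\mathcal H^{m},
\]
with $\bS'(A)\geq0$. Lemma~\ref{lem:cone}-(ii), applied to an orthonormal basis of $\nu^\perp$, gives $({\rm I}-\nu\otimes\nu,-\nu)\in\cK$. Clearly $(\bS'(A),0)\in\cK$ as well. Hence $(\bS,\mathbf 1_E)$ is admissible, and~\eqref{eq:var} follows from Theorem~\ref{thm:tensor}.

For the boundary of a polyhedron, the first variation is carried by the $(n-2)$-dimensional faces. Its density on $e$ is the sum of the two outer unit conormals, which has length $2\sin(\theta_e/2)$. This gives~\eqref{eq:poly}. If the polyhedron is convex, then $\sum_e\theta_e|e|$ is its total mean curvature in the sense of convex geometry, which is continuous in the Hausdorff distance. Along convex polyhedra converging to $\B^n$, both this sum and the left-hand side of~\eqref{eq:poly} tend to $m|\Sph^m|$. Since $2\sin(\theta/2)\leq\theta$, the constant is optimal.
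\end{proof}

\subsection{Maps of surfaces.}

\begin{proof}[Proof of Theorem~\ref{thm:wente}]
Here $\bn=d\Phi(e_1)\times d\Phi(e_2)$. Formula~\eqref{eq:stokes} with $Y(y)=y$ shows that the first integral in~\eqref{eq:wente} equals $3\int w_\Phi\rmd y$. As $w_\Phi$ takes integer values, $|w_\Phi|\leq|w_\Phi|^3$, and the first inequality follows. For $n=3$, Corollary~\ref{cor:maps} requires no bound on the Jacobian, and it gives
\[
3\int_{\R^3}|w_\Phi|^3\rmd y\,\leq\,\frac{4\pi}{(8\pi)^3}\left(\int_\Sigma|\Delta_g\Phi|\rmd\sigma\right)^3 ,
\]
which is the second inequality. For the unit sphere, all three quantities in~\eqref{eq:wente} equal $4\pi$.
\end{proof}

\subsection{Linked submanifolds.}

In the last proof all the rays issue from a single point. As in~\cite{BS}, this point is chosen on a mass minimizing filling of $\Sigma$.

\begin{proof}[Proof of Theorem~\ref{thm:link}]
By the theory of Federer and Fleming (see~\cite{Fed}), there is a compactly supported integral $n$-current $T$ of least mass among those with boundary $x_\#[\![\Sigma]\!]$. On open subsets of $\R^N$, the homology of integral currents agrees with singular homology. The support of $T$ therefore meets $\Gamma$, and after a translation we may assume that it does so at the origin. Let $r$ denote the distance from the origin, so that $r\geq d$ on $x(\Sigma)$. The monotonicity formula for minimizing currents gives $\|T\|(\{r<s\})\geq|\B^n|\min\{s,d\}^n$. Hence
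\begin{equation}
\label{eq:l1}
\int r^{-2}\rmd\|T\|=\int_0^{+\infty}\frac{2\,\|T\|(\{r<s\})}{s^{3}}\rmd s\,\geq\,\frac{|\Sph^{m}|}{n-2}\,d^{\,n-2}.
\end{equation}

Let $Y$ be a smooth vector field on $\R^N$, and let $Y^\perp$ be its component normal to $\Sigma$. For small $\tau>0$, push $T$ forward by the map ${\rm id}-\tau Y$, and restore the boundary by adding the band swept out by $\Sigma$ under this deformation. The mass of the resulting competitor exceeds that of $T$ by at most
\[
-\,\tau\int\dive_TY\rmd\|T\|+\tau\int_\Sigma|Y^\perp|\rmd\sigma+O(\tau^2).
\]
By minimality, $\int\dive_TY\rmd\|T\|\leq\int_\Sigma|Y^\perp|\rmd\sigma$. We choose $Y(y)=y/(r^2+\ep)$, for which $\dive_TY\geq(n-2)/(r^2+\ep)$, and we let $\ep\to0$. Writing $t=|x^\perp|/r\in[0,1]$ on $\Sigma$, we obtain
\begin{equation}
\label{eq:l2}
(n-2)\int r^{-2}\rmd\|T\|\,\leq\int_\Sigma\frac tr\rmd\sigma .
\end{equation}

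Finally, the first variation formula on $\Sigma$, applied to the unit vector field $x/r$, gives
\begin{equation}
\label{eq:l3}
\int_\Sigma|\vH|\rmd\sigma\,\geq\int_\Sigma\dive_\Sigma\Big(\frac xr\Big)\rmd\sigma
=\int_\Sigma\frac{n-2+t^2}r\rmd\sigma\,\geq\,(n-1)\int_\Sigma\frac tr\rmd\sigma .
\end{equation}
In the last step we used that $n-2+t^2-(n-1)t=(1-t)(n-2-t)\geq0$ for $n\geq3$. Inequalities~\eqref{eq:l1}, \eqref{eq:l2} and~\eqref{eq:l3} together yield~\eqref{eq:link}. For the sphere of radius $d$ in the statement, both sides equal $d^{\,n-2}$.
\end{proof}

\end{document}
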